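\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,a4wide,hyperref}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbf G}\newcommand{\Gt}{\widetilde{\mathbf G}}\newcommand{\Xt}{\widetilde X}
\renewcommand{\O}{\mathcal O}\newcommand{\m}{\mathfrak m}\newcommand{\HH}{\mathbb H}
\newcommand{\D}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}\newcommand{\rhobar}{\bar\rho}\newcommand{\dt}{\tilde\delta}
\newcommand{\Xtri}{X_{\mathrm{tri}}}\newcommand{\Shat}{\widehat S_\infty}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\loc}{loc}\DeclareMathOperator{\Frob}{Frob}\DeclareMathOperator{\Fil}{Fil}
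\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\ur}{ur}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjecturestar}{Conjecture}
\newtheorem*{theoremstar}{Theorem}
\numberwithin{equation}{subsection}
\title[A conjecture of Venkatesh over totally real fields]{On overconvergent cohomology and a conjecture of Venkatesh over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $F$ be a totally real field, for instance $\Q$, and $\Pi$ a cohomological cuspidal automorphic representation of $\GL_n/F$ with $p$-adic Galois representation $\rho$. Under large image and local genericity assumptions at a totally split prime $p$, we prove the $p$-adic form of Venkatesh's conjecture: the $\Pi$-part of cohomology is free over the exterior algebra on the dual of $H^1_f(F,\ad\rho(1))$, which acts canonically by derived Hecke operators. We assume no conjecture on torsion classes and no Leopoldt-type conjecture, and the weight and slope are arbitrary. The main step is a local-global compatibility theorem, with no nilpotent ideal, for patched overconvergent cohomology.
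\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F$ be a totally real field, $\G=\GL_n/F$, and $\Pi$ a cuspidal automorphic representation which contributes to the cohomology of a locally symmetric space $X_U$ of $\G$ with coefficients in an algebraic local system $\sigma$ over a $p$-adic field $E$. Put
\[
q_0=[F:\Q]\lfloor n^2/4\rfloor,\qquad l_0=[F:\Q]\lceil n/2\rceil-1,\qquad m=\dim(\Pi^\infty)^U .
\]
The Hecke eigenvalues of $\Pi$ occur in $l_0+1$ consecutive degrees:
\[
\dim_E H^{q_0+i}(X_U,\sigma)_\Pi=m\binom{l_0}{i}.\tag{$\star$}
\]
Let $\rho\colon\Gamma_F\to\GL_n(E)$ be the Galois representation of $\Pi$ \cite{HLTT,Sch}, and let $V_\Pi=H^1_f(F,\ad\rho(1))$. Venkatesh \cite{Ven} constructed derived Hecke operators, which raise the cohomological degree, and proposed that they account for $(\star)$.

\begin{conjecturestar}[Venkatesh, $p$-adic form]
The space $V_\Pi$ has dimension $l_0$. Derived Hecke operators define a natural action of $\bigwedge^*V_\Pi^\vee$ on $H^*(X_U,\sigma)_\Pi$, which is freely generated in degree $q_0$.
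\end{conjecturestar}

The theorems of Venkatesh and of Galatius--Venkatesh \cite{GV} in this direction concern split groups over $\Q$. They assume local-global compatibility for torsion classes, together with the absence of torsion and of congruences at the base level. Hansen--Thorne \cite{HT} treat $\GL_n/\Q$ under hypotheses on eigenvarieties. Molin \cite{Mol24} treats $\mathrm{PGL}_2$ over CM fields by means of completed homology, assuming among other things a vanishing conjecture and a conjecture of Jannsen.

Over CM fields, much of the required local-global compatibility is now available \cite{ACC,AHTWa}. This has led to the vanishing of adjoint Selmer groups \cite{AHTWb}, and to a free action of a derived deformation ring which a priori depends on choices \cite{Mol26}. These results use unitary Shimura varieties and auxiliary $p$-adic places. One can deduce statements about $\rho$ over $\Q$ from them by base change. The conjecture, however, is about operators on the cohomology of $X_U$ itself, and base change gives no map on cohomology through which to transport them. We prove the conjecture over totally real fields, including its original setting $F=\Q$.

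\begin{theoremstar}[Theorem \ref{main}]
Let $p>2n+1$ be totally split in $F$, and assume the following.
\begin{itemize}
\item[(i)] For $v\mid p$, $\Pi_v$ is unramified with distinct Satake parameters.
\item[(ii)] The group $\rhobar(\Gamma_{F(\zeta_p)})$ is enormous \cite[\S6.2]{ACC}. There is a prime $l\equiv1\bmod p$, totally split in $F$, such that $\rhobar$ is unramified with distinct Frobenius eigenvalues at each place above $l$.
\item[(iii)] At each ramified place $v$ of $\Pi$, the representation $\mathrm{WD}(\rho_v)$ is generic, that is, $H^0(F_v,\ad\rho(1))=0$.
\end{itemize}
Then $\dim V_\Pi=l_0$, and $H^*(X_U,\sigma)_\Pi$ is free of rank $m$ over $\bigwedge^*V_\Pi^\vee$. The action is by derived Hecke operators, and is uniquely characterised by a reciprocity law at Taylor--Wiles places.
\end{theoremstar}

For $F=\Q$ the second half of (ii) follows from the first. Assumption (iii) is expected always to hold, and is empty in level one. Dualising gives the homological form of the conjecture stated in \cite{Mol24}; see Corollary \ref{homology}. We do not address the rationality of the action, which is the motivic part of Venkatesh's conjecture. Like the results of \cite{Sch} over totally real fields, our proof uses Arthur's classification for symplectic groups \cite{Art}, and so relies on the results on which that work depends.

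The difficulty is to show that the first-order deformations of $\rho$ produced by Taylor--Wiles patching are crystalline. A statement modulo a nilpotent ideal does not suffice for this. We place $X_U$ in the boundary of the Hilbert--Siegel variety of $\Sp_{2n}/F$, of complex dimension $d$. We then use overconvergent cohomology for a Borel subgroup of $\Sp_{2n}$ which is \emph{not} contained in the Siegel parabolic. By varying this Borel subgroup, any degree of cohomology of $X_U$ can be moved to degree $d$, with no auxiliary place. In degree $d$, a vanishing theorem of Yang--Zhu \cite{YZ} shows that the boundary cohomology is a quotient of a torsion-free module. Identities satisfied by cusp forms therefore hold on it exactly.

The identities we need are the equations of the trianguline variety. These involve matrices, whereas the Hecke algebra only sees traces, and we pass from one to the other by averaging over a torus. The outcome is that the deformations are trianguline for a non-critical refinement, hence crystalline. Global duality and the lemma of Calegari--Geraghty \cite{CG} then finish the proof.

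Shifting degrees in the boundary is an idea of \cite{ACC}, whose ordinary case rests on computations of Hauseux \cite{Hau}. McDonald \cite{McD} used the boundary of unitary Shimura varieties to triangulate points of eigenvarieties over CM fields. Our patching follows \cite{GN}, our comparison of two twists is a variant of the twisting argument of \cite{Sch}, and the use of eigenvarieties for this conjecture goes back to \cite{HT}.

\subsection*{Outline}
Section \ref{s2} fixes notation and defines the derived Hecke operators. Section \ref{s3} contains the facts we need about pseudocharacters and triangulations. In Section \ref{s4} we introduce patched overconvergent cohomology and analyse the boundary. Section \ref{s5} proves local-global compatibility and the main theorem.

\section{Setup and preliminaries}\label{s2}
We assume throughout that $n\ge2$, that $l_0>0$, that $p>2n+1$ is totally split in $F$, and that (i)--(iii) hold. The field $E$ is sufficiently large, with integers $\O$, uniformiser $\varpi$ and residue field $k$. Uniformisers correspond to geometric Frobenius elements. The cyclotomic character $\omega$ thus corresponds to the character $z|z|$ of $\Q_p^\times$, and has weight $1$. Its projection to $1+p\Z_p$ is $\langle\omega\rangle$. We write $E[\epsilon]$ for the dual numbers.

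\subsection{Locally symmetric spaces}
Let $K_\infty=\prod_{v\mid\infty}\mathrm O(n)$ and
\[
X_U=\G(F)\backslash\G(\A_F)/\R_{>0}K_\infty U,\qquad d=[F:\Q]\,n(n+1)/2 ,
\]
so that $\dim X_U=d-1$. We take $U$ neat and maximal at $p$. For a dominant weight $\lambda$, let $\sigma_\lambda$ be the dual of the representation of highest weight $\lambda$, and $\sigma_\lambda^\circ$ a lattice in it. We assume that $\Pi$ contributes to $H^*(X_U,\sigma)$ with $\sigma=\sigma_\lambda$. Every regular algebraic cuspidal representation does so for suitable $U$ and $\lambda$, after a quadratic twist if $n$ is odd. Let $\m$ be the maximal ideal of the spherical Hecke algebra attached to $\rhobar$.

Fix a Dirichlet character $\psi$ whose order is a prime different from $p$ and greater than $[F:\Q]n(n+3)$. We require its conductor to be a prime different from $p$ at which $F$ and $\Pi$ are unramified. Regard $\psi$ as a character of $\Gamma_F$, and put
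\[
\bar r=\rhobar\bar\psi\bar\omega^{-1}\oplus1\oplus(\rhobar\bar\psi\bar\omega^{-1})^\vee .
\]
The operators defined below commute with change of level at any fixed finite set of places. We may therefore shrink $U$, and assume that $U^p$ is a principal congruence subgroup killed by $\psi\circ\det$. Let $S$ consist of the places above $p$ and those at which $U$ is not maximal.

\subsection{Galois cohomology}
For $v\mid p$, the representation $\rho_v$ is crystalline, its weights $k_{v,1}>\dots>k_{v,n}$ are $k_{v,i}=\lambda_{v,i}+1-i$, and its Frobenius eigenvalues are given by the Satake parameters. This follows from the main theorem of \cite{AHTWa} and its corollary, after quadratic base change. At every unramified place, including those above $p$, no ratio of Satake parameters equals $q_v$, because $\Pi_v$ is generic and essentially unitary. Together with (iii), this gives
\begin{equation}\label{local}
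\begin{gathered}
H^1_f(F_v,\ad\rho)=H^1_g(F_v,\ad\rho)\quad(v\mid p),\\
H^1_f(F_v,\ad\rho)=H^1(F_v,\ad\rho),\quad H^1_f(F_v,\ad\rho(1))=0\quad(v\in S,\ v\nmid p).
\end{gathered}
\end{equation}

\begin{lemma}\label{GW}
We have $\dim V_\Pi\ge l_0+\dim H^1_f(F,\ad\rho)$.
\end{lemma}
\begin{proof}
By the Greenberg--Wiles formula,
\[
\dim V_\Pi-\dim H^1_f(F,\ad\rho)=\sum_{v\mid\infty}\dim H^0(F_v,\ad\rho)-[F:\Q]\tfrac{n(n-1)}2-1 .
\]
The centraliser of an involution in $\GL_n$ has dimension at least $\lceil n^2/2\rceil$.
\end{proof}

For each $v\mid p$, order the crystalline eigenvalues $\varphi_{v,1},\dots,\varphi_{v,n}$ so that the resulting flag is transverse to the Hodge filtration. This is possible because the eigenvalues are distinct. The corresponding triangulation of $\rho_v$ is called non-critical. Its parameter is
\begin{equation}\label{noncrit}
\big(\ur(\varphi_{v,i})z^{k_{v,i}}\big)_{1\le i\le n}.
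\end{equation}

\subsection{Derived Hecke operators}
A \emph{Taylor--Wiles place of level $N$} is a place $u\notin S$ such that $q_u\equiv1\bmod p^N$ and $\bar r(\Frob_u)$ has $2n+1$ distinct eigenvalues, together with an ordering of the eigenvalues of $\rhobar(\Frob_u)$. Put $\Delta_u=(k(u)^\times/p^N)^n$.

Let $U_0(u)\subset U$ be the subgroup of Iwahori level at $u$. At the level $U_1(u)=\ker(U_0(u)\to\Delta_u)$, the torus acts on cohomology through Hecke operators $t_{u,1},\dots,t_{u,n}$, which are characters of $F_u^\times$; see \cite[\S2.2]{ACC}. Their restrictions to the units are the diamond operators. The ordering of eigenvalues defines a maximal ideal $\m_u$ of the Hecke algebra enlarged by these operators. Pullback and projection give an isomorphism
\begin{equation}\label{TW}
H^*(X_U,W)_\m\cong H^*(X_{U_0(u)},W)_{\m_u}
\end{equation}
for any finite coefficient system $W$ coming from $p$. Indeed, the Iwahori--Hecke algebra modulo $\varpi$ is the group algebra of the extended affine Weyl group. The spherical vectors are the invariants of the finite Weyl group, which has order prime to $p$ and acts freely on the relevant characters. See \cite[\S6]{Ven} or \cite[\S6]{KT}. The same argument applies to $\Sp_{2n}$ and $\bar r$.

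A homomorphism $\beta\colon\Delta_u\to\O/p^N$ defines a class in $H^1(X_{U_0(u)},\O/p^N)$. Transporting cup product with this class through \eqref{TW} gives an operator $T_{u,\beta}$ of degree one on $H^*(X_U,\sigma^\circ/p^j)_\m$, for all $j\le N$. It is a composite of restriction, Hecke operators at $u$, a cup product and corestriction. It is therefore induced by an element of the derived Hecke algebra at $u$. As $N\to\infty$, a sequence $T_{u_N,\beta_N}$ has limit points in $\End H^*(X_U,\sigma^\circ)_\m$. These belong to the global derived Hecke algebra of \cite{Ven}.

Let $\rho^\circ$ be a lattice in $\rho$, and $V^\circ\subset V_\Pi$ the lattice of classes coming from $\ad\rho^\circ(1)$. The unramified cohomology of $\ad\rho^\circ(1)/p^N$ at $u$ is that of its diagonal part. Kummer theory identifies it with $\Delta_u\otimes\O$, so we obtain
\[
\loc_u\colon V^\circ\to\Delta_u\otimes\O .
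\]

\begin{lemma}\label{primes}
There are sets $Q_N$ of Taylor--Wiles places of level $N$, of cardinality independent of $N$, such that $\bigoplus_{u\in Q_N}\loc_u$ is injective modulo $\varpi$. They can be chosen to work for any two given characters $\psi$ at once. The prime $l$ in \textup{(ii)} can be chosen outside $S$ so that $\bar r$ has distinct Frobenius eigenvalues at each place above $l$.
\end{lemma}
\begin{proof}
The space $V^\circ/\varpi$ embeds in $H^1(F,\ad\rhobar(1))$. Since the image is enormous, $p\nmid n$ and $\zeta_p\notin F$, each non-zero class is detected by a Chebotarev set of places $u$ with $q_u\equiv1\bmod p^N$ and $\rhobar(\Frob_u)$ regular semisimple \cite[\S6.2]{ACC}. The extension defining this set is unramified at the conductor of $\psi$, so $\psi(\Frob_u)$ may be prescribed freely. At most $n(n+3)/2$ of its values make $\bar r(\Frob_u)$ irregular, and this is less than half of them. The same argument applies to $l$, with at most $[F:\Q]n(n+3)/2$ excluded values.
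\end{proof}

We fix such an $l$, and use only Taylor--Wiles places not dividing it.

\section{Galois deformation theory}\label{s3}
\subsection{Pseudocharacters}
Let $\mathsf T\colon\Gamma\to A$ be a pseudocharacter of dimension $2n+1$ over a henselian local ring in which $(2n+1)!$ is invertible. Suppose it is residually the sum of three distinct absolutely irreducible traces. Then $A[\Gamma]/\ker\mathsf T$ is a generalised matrix algebra \cite[Thm.~1.4.4]{BC}. This means that it has three blocks, the diagonal blocks are matrix algebras over $A$, and the other blocks have entries in $A$-modules $\mathcal A_{ij}$. A product of off-diagonal entries around a closed path of blocks is an element of the maximal ideal of $A$.

\begin{lemma}\label{reducible}
Let $\Gamma'\subset\Gamma$ be a normal subgroup and $\nu\colon\Gamma/\Gamma'\to E^\times$ a character with $\nu^2\ne1$. Let $r_1,r_0,r_{-1}$ be representations of $\Gamma$ whose restrictions to $\Gamma'$ are absolutely irreducible and distinct. Suppose $\mathsf T,\mathsf T'\colon\Gamma\to E[\epsilon]$ are pseudocharacters which lift $\sum\tr r_i$ and $\sum\nu^i\tr r_i$ and agree on $\Gamma'$. Then $\mathsf T=\sum\tr\tilde r_i$ and $\mathsf T'=\sum\nu_i\tr\tilde r_i$, where $\tilde r_i$ deforms $r_i$ and $\nu_i$ is a character of $\Gamma/\Gamma'$ deforming $\nu^i$.
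\end{lemma}
\begin{proof}
Let $\mathcal G=E[\epsilon][\Gamma]/\ker\mathsf T$, and let $\mathcal G'$ be the image of $E[\epsilon][\Gamma']$. The latter surjects onto $\prod\End(r_i)$. We may therefore choose the matrix units and block idempotents $e_i$ inside $\mathcal G'$, which then contains the diagonal blocks. For $g\in\Gamma$, the elements $ge_ig^{-1}$ are another lift to $\mathcal G'$ of the same idempotents. So there is a unit $h\in\mathcal G'$ such that $h^{-1}g$ commutes with every $e_i$. Then $h^{-1}g$ is block diagonal, and $g\in\mathcal G'$.

It follows that $\mathcal G=E[\epsilon][\Gamma']/\ker(\mathsf T|_{\Gamma'})$, and the same holds for $\mathsf T'$. We obtain two homomorphisms $\Gamma\to\mathcal G^\times$ which agree on $\Gamma'$. Their ratio at $g$ centralises the image of $\Gamma'$, so is a central element $\sum\nu_i(g)e_i$, with $\nu_i(g)\equiv\nu(g)^i$. Centrality means that $\nu_i(g)-\nu_j(g)$ kills $\mathcal A_{ij}$. Taking $\nu(g)^2\ne1$ gives $\mathcal A_{ij}=0$ for $i\ne j$.
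\end{proof}

\subsection{The trianguline variety}
Fix $v\mid p$. Let $\mathfrak X$ be the rigid space of framed deformations of $\bar r_v$, and $\mathcal T$ the space of characters of $\Q_p^\times$. A parameter $(\delta_i)\in\mathcal T^{2n+1}$ is \emph{regular} if no ratio $\delta_i/\delta_j$ with $i\neq j$ is $z^{-a}$ or $z^{a+1}|z|$ for an integer $a\ge0$. Let $U_{\mathrm{tri}}$ be the set of pairs $(r,\delta)$ such that $\delta$ is regular and $r$ has a triangulation with parameter $\delta$. Let $\Xtri\subset\mathfrak X\times\mathcal T^{2n+1}$ be its reduced Zariski closure.

\begin{proposition}\label{tri}
\begin{itemize}
\item[(a)] An $E[\epsilon]$-point $(r,\delta)$ of $\Xtri$ centred in $U_{\mathrm{tri}}$ is trianguline with parameter $\delta$.
\item[(b)] If $(r,\delta)$ is any closed point of $\Xtri$, then $r$ has a triangulation with parameter $(\delta_iz^{-a_i})$, where $a_i\in\Z$ and $a_1+\dots+a_i\ge0$ for all $i$.
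\end{itemize}
\end{proposition}
\begin{proof}
By \cite[Thm.~2.6]{BHS} and its proof, $U_{\mathrm{tri}}$ is open in $\Xtri$, and the space of rigidified triangulated representations maps smoothly onto it. This gives (a).

For (b), apply \cite[Cor.~6.3.10, Thm.~6.3.13]{KPX}. After a proper birational modification of the reduced base, the universal $(\varphi,\Gamma)$-module $D$ has a filtration which is a triangulation with parameter $\delta$ on a dense open set, and everywhere after inverting Fontaine's $t$. Locally we get maps $\mathcal R(\delta_1\cdots\delta_i)\to\bigwedge^iD[1/t]$ which are non-zero in every fibre. They have no poles, since they have none on a dense open set. Saturating the filtration in a fibre gives the required triangulation, and $a_1+\dots+a_i$ is the order of vanishing of the $i$th map along $t$.
\end{proof}

We will apply this to direct sums in which weights belonging to different summands are incongruent modulo $\Z$. Any triangulation of such a sum, over $E$ or $E[\epsilon]$, is a shuffle of triangulations of the summands. Indeed, its first step maps to zero in all summands but one, and one continues by induction.

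\section{Overconvergent cohomology and the boundary}\label{s4}
Let $\Gt=\Sp_{2n}/F$. Let $P$ be its Siegel parabolic, with Levi factor $M=\G$ and unipotent radical $P^u$. The two groups share the diagonal torus. We give $\Gt$ the principal tame level corresponding to $U^p$, and write $\tilde\m$ for the maximal ideal attached to $\bar r$. Its locally symmetric spaces $\Xt$ have dimension $2d$. At Taylor--Wiles places we use a Borel subgroup contained in $P$.

\subsection{Patched cohomology}
The constructions in this subsection and the next apply to both groups; we write them for $X$. Let $T$ be the $(F\otimes\Q_p)$-points of the torus, and $T_0$ its maximal compact subgroup. Let $B=TB^u$ be a Borel subgroup over $F\otimes\Q_p$, with opposite $\bar B$. For $\G$ it is always the upper triangular one. Let $B^u_0$ be the kernel of reduction modulo $p$ on $B^u(\Z_p)$, and $I=B^u_0\bar B(\Z_p)$. Let $T^+$ be the monoid of values at $p$ of dominant cocharacters.

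Fix sets $Q_N$ as in Lemma \ref{primes}, and a non-principal ultrafilter on the set of indices $N$. Limits in $N$ and the words `almost all $N$' refer to this ultrafilter. Put $s=n|Q_N|$, $\Delta=\Z_p^s$ and $S_\infty=\O[[\Delta]]$, and fix isomorphisms $\Delta/p^N\cong\prod_{u\in Q_N}\Delta_u$ factor by factor. The limit of the localisation maps is an injection
\[
\loc\colon V_\Pi\hookrightarrow\Delta\otimes E .
\]

Let $X_N$ have level $I$ at $p$ and Iwahori level at $Q_N$, with maximal ideal $\m_N$ as in \eqref{TW}. A finite $\O[I\times\Delta]$-module $W$ defines a local system on $X_N$ for large $N$. By \eqref{TW} and d\'evissage, the order of $H^i(X_N,W)_{\m_N}$ is bounded. Let $\HH^i(X,W)$ be the ultraproduct of these groups. We extend this to compact modules by inverse limits, and to compact modules with $p$ inverted by inverting $p$.

Long exact sequences and spectral sequences pass to $\HH^*$. Sequences of tame Hecke operators act on it, and so do the operators $U_t=[ItI]$ if the monoid $IT^+I$ acts on $W$. If $\Delta$ acts trivially on $W$, we recover the $\m$-part of cohomology at level $U^pI$. As in \cite[\S3.4]{GN}, a limit of minimal complexes gives a bounded complex $C$ of finite projective $\O[[I\times\Delta]]$-modules with $\HH^*(X,W)=H^*\Hom(C,W)$. The Hecke operators lift to $\Hom(C,W)$, since their matrices at finite level lie in compact sets.

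\subsection{Overconvergent coefficients}
Let $R$ be the ring of bounded functions on a small open polydisc in the character space of $T_0\times\Delta$, centred at a point $(\kappa_0,1)$. It is a power series ring over $\O$ with $p$ inverted. Let $\kappa\colon T_0\to R^\times$ be the universal weight.

Choose a basis $n_i$ of the uniform group $B_0^u$ consisting of root elements, put $b_i=n_i-1$, and fix $\varrho<1$ close to $1$. Let
\[
\D_\kappa=\Big\{\sum_\alpha c_\alpha b^\alpha : c_\alpha\in R,\ |c_\alpha|\varrho^{|\alpha|}\text{ bounded}\Big\}
\]
be the module of distributions on $I/\bar B(\Z_p)=B^u_0$ induced from $\kappa^{-1}$; see \cite[\S3]{JN}. The group $\Delta$ acts through $R$, and $T^+$ acts by pushforward along conjugation. The unit ball is compact in the weak topology and stable under $IT^+I$. We use the following standard facts \cite{Urb,Han,JN}. They are statements about coefficient modules and finite projective complexes, so they apply to $C$.

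\emph{Slopes.} Fix a strictly dominant $t\in T^+$ and $h\geq0$. After shrinking the disc, $\HH^*(X,\D_\kappa)$ has a slope decomposition for $U_t$. The part of slope $\le h$ is computed by a perfect complex of $R$-modules, compatibly with base change. On it, $\kappa$ and the operators $U_{t'}$ for $t'\in T^+$ combine into a character $\delta$ of $T$. A \emph{point} is a system of eigenvalues of $R$, $\delta$ and the tame Hecke operators. The completion at a point is independent of $t$, $h$, $\varrho$ and the disc.

\emph{Classicality.} Let a point have dominant algebraic weight $\mu$. Its \emph{companions} are obtained by replacing $\mu$ with $w\cdot\mu$ for $w\neq1$ in the Weyl group, keeping the tame eigenvalues and the smooth part of $\delta$. If no companion occurs in any degree, the locally analytic BGG resolution shows that $\D_\mu\to\sigma_\mu$ induces an isomorphism at the point. This holds for all points of slope $\le h$ once $\mu$ is sufficiently regular.

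We attach to $\delta$ a \emph{parameter} at each $v\mid p$. For $\G$, the character $\delta_{v,i}$ is the $i$th coordinate of $\delta$ at $v$ multiplied by $\omega^{1-i}$. Thus $\Pi$ has a point $x$ with parameter \eqref{noncrit}, and the companions of $x$ are obtained by permuting the $k_{v,i}$.

For $\Gt$, let $\eta_B$ be the half-sum of the positive roots. The parameter $\dt_v\in\mathcal T^{2n+1}$ consists of the $n$ coordinates of $\delta\cdot(\omega\circ\eta_B)$ at $v$, their inverses, and $1$. They are listed in the order that $B$ defines on the weights of the standard representation of $\mathrm{SO}_{2n+1}$.

\subsection{The symplectic group}
\begin{proposition}\label{vanish}
For every compact coefficient module $W$ we have $\HH^i(\Xt,W)=0$ for $i<d$. For finite $W$, the group $H^d(\Xt_N,W)_{\tilde\m_N}$ surjects onto the $\tilde\m_N$-part of the degree $d$ cohomology of the Borel--Serre stratum of $P$.
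\end{proposition}
\begin{proof}
We use the following theorem of Yang--Zhu \cite{YZ}. Take a Shimura variety of abelian type, split and hyperspecial at $l$, and let $p$ exceed the Coxeter numbers of its simple factors. Localise its mod $p$ cohomology at a Satake parameter on which no root takes the values $1$ or $l^{\pm1}$. Then $H^i$ vanishes below the middle degree and $H^i_c$ vanishes above it.

At principal level, $\Xt$ is a connected component of a Hilbert--Siegel Shimura variety. By Lemma \ref{primes}, the theorem applies to every Satake parameter of the similitude group lying above $\tilde\m$. By Hochschild--Serre, the vanishing extends to the levels and coefficients considered here. This gives the first claim, and surjectivity onto the cohomology of the whole boundary.

The constituents of $\bar r$ have dimensions $n,1,n$. The Galois representations attached in \cite{Sch} to mod $p$ classes of the Levi factors therefore show that only the stratum of $P$ survives localisation, exactly as in \cite[Thm.~2.4.2]{ACC}.
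\end{proof}

A weight $\mu$ is \emph{pure} if $\mu_{v,i}+\mu_{v,n+1-i}$ is independent of $v$ and $i$. Since $l_0>0$, this is a proper linear condition. Call a $B$-dominant weight $\mu$ of $\Gt$ \emph{good} if it is sufficiently regular in terms of $h$, and no Weyl conjugate of $\mu+\eta_B$ is pure.

\begin{proposition}\label{classical}
Let $\mu$ be good, and $\xi$ a character of $\Delta/p^N$. Then $H^*(\Xt_N,\sigma_\mu\otimes\xi)_{\tilde\m_N}$ is cuspidal and concentrated in degree $d$. Each automorphic representation contributing to it has a semisimple self-dual Galois representation $r$ of dimension $2n+1$. This is unramified outside $S\cup Q_N$, matches the Hecke eigenvalues there, and has the following properties.
\begin{itemize}
\item[(a)] For $u\in Q_N$ and $g$ in the Weil group of $F_u$,
\[
\tr r(g)=1+\sum_i\big(t_{u,i}(g)+t_{u,i}(g)^{-1}\big).
\]
\item[(b)] For $v\mid p$, $r_v$ is semistable with the weights $k_1>\dots>k_{2n+1}$ of $\dt_v$, and
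\[
\det\big(Y-\varphi\mid D_{\mathrm{st}}(r_v)\big)=\prod_i\big(Y-p^{-k_i}\dt_{v,i}(p)\big).
\]
\end{itemize}
The right-hand sides are central Hecke operators, so act by scalars.
\end{proposition}
\begin{proof}
Non-Eisenstein rational cohomology of $\G$ is cuspidal, and so vanishes in non-pure weights; compare \cite[Thm.~2.4.10]{ACC}. By Kostant's theorem the localised boundary cohomology vanishes. Interior cohomology in regular weight comes from discrete series, and is cuspidal and of degree $d$.

Since $\mu$ is regular, the global Arthur parameters are generic. We transfer to $\GL_{2n+1}$ by \cite{Art}, and take the sum of the Galois representations of the self-dual cuspidal constituents. Then (a) and (b) follow from their local-global compatibility \cite{Car12,Car14} and the compatibility of Arthur's local correspondence with cuspidal support \cite{Xu}.
\end{proof}

\subsection{The boundary}
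Let $B\subset\Gt$ meet $M$ in the upper triangular subgroup. Let $e=\dim(B^u\cap P^u)$, and let $\Sigma$ be the sum of the roots in $B^u\cap P^u$. As $B$ varies, $e$ takes every value in $[0,d]$, since the lengths of Kostant representatives do.

\begin{theorem}\label{boundary}
Suppose that all coordinates of $\kappa_0$ have weight in $\alpha+\Z$, for some $\alpha\in\Z_p\setminus\Q$. After shrinking the disc, there is a surjection
\[
\HH^d(\Xt,\D_\kappa)^{\le h}\twoheadrightarrow\HH^{d-e}(X,\D_{\kappa\Sigma})^{\le h},
\]
where the target is localised at the maximal ideal of $\rhobar\bar\psi$. It commutes with $R$ and the $U_t$, and with the tame operators via the Satake map.
\end{theorem}
\begin{proof}
\emph{Step 1: the Siegel stratum.} Let $\cY$ be the open and closed part of the stratum of $P$ given by the identity double coset away from $p$. Restriction to $\cY$ is compatible with the Satake map and the $t_{u,i}$; see \cite[\S2]{ACC}. We localise its cohomology at the maximal ideal of $M$ in the statement. By Proposition \ref{vanish}, $\HH^d(\Xt,\D_\kappa)$ surjects onto $\HH^d(\cY,\D_\kappa)$.

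At infinite level at $p$, the cohomology of $\cY$ with finite coefficients is parabolically induced from the corresponding complex $\widetilde C$ for $M$; compare \cite[\S5.4]{ACC}. The scalar matrix $\gamma=1+p$ in $M$ acts on $\widetilde C$ by a $P$-equivariant automorphism. This gives an operator $Z$ on the cohomology of $\cY$ with any coefficients, commuting with all Hecke operators.

\emph{Step 2: Bruhat cells.} We have $\cY=\bigsqcup_w\cY_w$, indexed by the double cosets $PwI$. For $n\in B^u$, the point $Pwnt$ lies in the $B$-orbit of $Pw$. It can therefore lie in $Pw'I$ only if $w'\le w$ in the closure order of $B$-orbits. So $U_t$ is triangular for this decomposition.

For $w=1$, put $P_0=P\cap I$. An element $n\in B_0^u$ satisfies $nt\in PI$ exactly when $n\in(B_0^u\cap P)\,tB_0^ut^{-1}$. Hence the diagonal block of $U_t$ is $[P_0tP_0]$. Conjugation by $w$ turns $\cY_w$ into the first cell for $wBw^{-1}$ and the weight $w\kappa$. It thus suffices to analyse $\cY_1$.

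\emph{Step 3: normal derivatives.} Write $B^u_0=(B^u_0\cap P)\times(B_0^u\cap\bar P^u)$. Let $\Fil_j\subset\D_\kappa$ consist of the distributions which kill all functions vanishing to order $j+1$ along $B^u_0\cap P$. It is stable under $P_0$ and $T^+$. Its graded piece $\gr_a$ is the tensor product of the distributions on $B_0^u\cap P$ with $\operatorname{Sym}^a\operatorname{Lie}(B^u\cap\bar P^u)$.

The element $t^i$ contracts every normal coordinate by at least $p^i$. By Taylor's formula, it multiplies the unit ball of $\D_\kappa/\Fil_j$ into $p^{i(j+1)-c}$ times itself, with $c$ independent of $i$. Since $U_t^i=U_{t^i}$, all slopes on $\HH^*(\cY_1,\D_\kappa/\Fil_j)$ are at least $j+1$. For $j\geq h$ we may therefore replace $\D_\kappa$ by $\Fil_j$.

\emph{Step 4: the unipotent radical.} Write $P^u\cap I=P'\times P''$, with $P'\subset B^u$ and $P''\subset\bar B$. Then $P'\cong\Z_p^e$. There is a Hecke-equivariant Leray spectral sequence
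\[
\HH^i\big(X,H^{i'}(P'\times P'',\gr_a)\big)\Rightarrow\HH^{i+i'}(\cY_1,\gr_a).
\]
Order the basis $n_i$ so that $P'$ comes first. The cohomology of $P'$ is then the Koszul complex of the first $e$ variables $b_i$. It is concentrated in degree $e$, where it is the module of coinvariants twisted by $\Sigma^{-1}$.

On this module $\gamma$ acts by a scalar. Since $\gamma$ conjugates $P''$ by the power $(1+p)^2$, an open subgroup of $P''$ acts trivially. Consequently $\gamma$ acts on $H^{e+b}(P'\times P'',\gr_a)$, for $b\ge0$, by
\[
(\kappa\Sigma)(\gamma)^{-1}(1+p)^{-2(a+b)} .
\]
As $\gamma$ is central in $M\cap I$, it acts trivially on the cohomology of that group. So $Z$ acts on the corresponding term of the spectral sequence by the inverse scalar. In particular, $Z=(\kappa\Sigma)(\gamma)$ only when $a=b=0$.

We claim that this remaining coefficient module $H^e(P'\times P'',\gr_0)$ is the module $\D_{\kappa\Sigma}$ for $M$. It is free of rank one over the distributions on $B_0^u\cap M$. A generating line comes from the distributions supported on $P'$, which are stable under $\bar B\cap M\cap I$, under $P'\times P''$ and under $T^+$. The first of these groups acts on the line by $(\kappa\Sigma)^{-1}$. The monoid $T^+$ acts by conjugation, restriction in $P''$ and corestriction in $P'$. It fixes the generator, because corestriction in top degree is the natural map on coinvariants. This proves the claim.

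\emph{Step 5: separating the cells.} If $w$ is not in the Weyl group of $M$, it changes $c>0$ signs. At the centre of the disc, the eigenvalues of $Z$ on $\cY_w$ are then powers of $1+p$ with exponent in $(n[F:\Q]-2c)\alpha+\Z$. As $\alpha$ is irrational, they differ from $(\kappa_0\Sigma)(\gamma)$.

Only finitely many eigenvalues occur. Shrink the disc so that all the others differ from $(\kappa\Sigma)(\gamma)$ by units. The generalised $(\kappa\Sigma)(\gamma)$-eigenspace of $Z$ in $\HH^d(\cY,\D_\kappa)^{\le h}$ is then a direct summand, and by Steps 2--4 it is $\HH^{d-e}(X,\D_{\kappa\Sigma})^{\le h}$.
\end{proof}

At each $v\mid p$ we have $\eta_B=\Sigma+(-1,\dots,-n)$. So under this surjection $\dt_v$ becomes a shuffle, determined by $B$, of the three sequences
\begin{equation}\label{shuffle}
(\delta_{v,1}\omega^{-1},\dots,\delta_{v,n}\omega^{-1}),\qquad(1),\qquad(\delta_{v,n}^{-1}\omega,\dots,\delta_{v,1}^{-1}\omega).
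\end{equation}
Likewise, the Satake map takes the Hecke polynomials of a representation $\rho'$ to those of $\rho'\omega^{-1}\oplus1\oplus(\rho'\omega^{-1})^\vee$.

\section{Main results}\label{s5}
\subsection{Local-global compatibility for the symplectic group}
Let $\cN=\HH^d(\Xt,\D_\kappa)^{\le h}$, and assume that $\kappa_0$ is a $p$-adic limit of algebraic weights. Good weights are then Zariski dense in every disc around $\kappa_0$.

\begin{lemma}\label{dense}
\begin{itemize}
\item[(a)] Let $\mu$ be good, and $(\tau_N)$ a sequence of integral Hecke operators. Suppose that for every $j$ and every finite order character $\xi$ of $\Delta$, the operator $\tau_N$ is zero modulo $\varpi^j$ on $H^d(\Xt_N,\sigma^\circ_\mu\otimes\xi)_{\tilde\m_N}$ for almost all $N$. Then $(\tau_N)$ kills $\HH^d(\Xt,\sigma_\mu^\circ\otimes S_\infty)$.
\item[(b)] For good $\mu$ in the disc, let $\cN_\mu$ be the completion at $\xi=1$ of the weight $\mu$ fibre of $\cN$. It is the slope $\le h$ part of the completion of $\HH^d(\Xt,\sigma_\mu\otimes S_\infty)$. An $R$-linear endomorphism of $\cN$ which kills every $\cN_\mu$ is zero.
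\end{itemize}
\end{lemma}
\begin{proof}
(a) By Proposition \ref{vanish}, $\HH^*(\Xt,\sigma^\circ_\mu\otimes S_\infty)$ is computed by a finite free complex starting in degree $d$. So its $H^d$ is torsion-free. By Proposition \ref{classical}, the higher cohomology vanishes rationally at $\xi=1$, hence on a dense open subset of $\operatorname{Spec}S_\infty[1/p]$.

Finite order characters in this subset are Zariski dense, so it suffices to treat the fibre at one of them. There the higher cohomology is killed by some $\varpi^c$. The same holds at level $N$ for almost all $N$, because the matrices of the differentials converge. Thus $\varpi^c$ times any degree $d$ class modulo $\varpi^j$ lifts to characteristic zero, and is killed by $\tau_N$ for almost all $N$. Now let $j\to\infty$.

(b) At $(\mu,1)$ the slope $\le h$ cohomology is classical and concentrated in degree $d$. Base change and d\'evissage give the first claim. The module $\cN$ is torsion-free, since $\HH^{d-1}(\Xt,\D_\kappa/f)=0$ for every non-zero $f\in R$. The second claim follows by density of good weights.
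\end{proof}

Let $R_N$ be the universal ring for self-dual pseudodeformations of $\tr\bar r$ on $\Gamma_{F,S\cup Q_N}$. The spherical Hecke algebra maps to $R_N$ with dense image, by matching Hecke polynomials with characteristic polynomials. The embedding dimension of $R_N$ is bounded in terms of $|Q_N|$ \cite[Lem.~2.13]{NT}. Hence
\[
R_\infty=\varprojlim_j\lim_NR_N/\m_{R_N}^j
\]
is a complete Noetherian local ring. It carries a pseudocharacter $\mathsf T$ of the abstract group $\Gamma_\infty=\prod_N\Gamma_{F,S\cup Q_N}$.

The lattices in Lemma \ref{dense}(a) are $R_N$-modules of bounded rank, by Proposition \ref{classical}. So the lemma applies to any sequence of spherical operators with image zero in $R_\infty$, and $R_\infty$ acts on $\cN$. In the same way, the identities of Proposition \ref{classical}(a) hold on $\cN$ for $\mathsf T$.

We now construct the averaging map. Fix $v\mid p$ and finitely many topological generators $g_j$ of $\Gamma_{F_v}$. Let $y^j_{ab}$ be the matrix entries of $r(g_j)$ minus the Teichm\"uller lifts of those of $\bar r(g_j)$. They embed $\mathfrak X$ in an open polydisc $\mathbb D$. Each variable is an arrow from one of the three blocks to another, or a loop. Call a monomial \emph{balanced} if it is invariant under conjugation by block scalar matrices. Such a monomial is a product of cycles of length at most three, and we fix one such factorisation.

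Choose matrix units in the generalised matrix algebra over $R_N$. We may take them to be $R_N$-linear combinations of a fixed finite subset of $\Gamma_F$. Indeed, they can be lifted inside the subalgebra generated by finitely many elements spanning the image of $\bar r$. By Cayley--Hamilton and Shirshov's theorem, this subalgebra is spanned by words of bounded length.

Each cycle now has a value in $\m_{R_N}$. Define a continuous $\O$-linear map
\[
\cE_N\colon\O[[y]]\to R_N
\]
by sending a balanced monomial to the product of the values of its cycles, and every other monomial to zero. Let $\cE\colon\O[[y]]\to R_\infty$ be the limit. It sends monomials of degree $j$ into $\m_{R_\infty}^{\lceil j/3\rceil}$.

\begin{lemma}\label{average}
Let $r$ be the semisimple representation attached to a point $R_N\to\overline\Z_p$. If $\Phi\in\O[[y]]\otimes\overline\Q_p$ vanishes at all points of $\mathfrak X$ isomorphic to $r_v$, then $\cE_N(\Phi)$ vanishes at this point.
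\end{lemma}
\begin{proof}
Write $r$ in a basis adapted to the matrix units. All cycles have absolute value less than one. So there is a non-empty open polyannular region of block scalar matrices $c$ for which all coordinates $y$ of $cr_vc^{-1}$ have absolute value less than one. The function $c\mapsto\Phi(cr_vc^{-1})$ is a convergent Laurent series on this region, and vanishes identically. Its constant term is the value of $\cE_N(\Phi)$.
\end{proof}

For an analytic function $\Phi=\sum\Phi_\nu y^\nu$ on $\mathbb D\times\mathcal T^{2n+1}$, put $\cE(\Phi)=\sum\Phi_\nu(\dt_v)\cE(y^\nu)$. After shrinking the disc, this converges in the Hecke algebra of $\cN$, since $\m_{R_\infty}$ acts topologically nilpotently over an affinoid.

\begin{theorem}\label{symplectic}
If $\Phi$ vanishes on $\Xtri$, then $\cE(\Phi)=0$ on $\cN$.
\end{theorem}
\begin{proof}
By Lemma \ref{dense}(b), it suffices to treat $\cN_\mu$ for a good weight $\mu$. Take the reduced semistable deformation ring of $\bar r_v$ with the corresponding weights $k_i$. After inverting $p$, it contains the coefficients of the characteristic polynomial of $\varphi$ \cite{Kis}. Let
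\[
J\subset\O[[y]][1/p][u_1,\dots,u_{2n+1}]
\]
be generated by the ideal of this ring and by lifts of the coefficients of $\det(Y-\varphi)-\prod(Y-p^{-k_i}u_i)$. We let $u_i$ act as $\dt_{v,i}(p)$.

Let $j$ be one of these generators, and $f\in\O[[y]]$. By Proposition \ref{classical}(b) and Lemma \ref{average}, $\cE_N(fj)$ kills the classical cohomology of weight $\mu$ for every $\xi$. After clearing denominators, Lemma \ref{dense}(a) shows that $\cE(J)$ kills $\cN_\mu$.

On $\cN_\mu$, the valuations of the eigenvalues of the $u_i$ are bounded in terms of $h$. Let $\mathcal V$ be the affinoid in the variables $u_i$ defined by these bounds. Because $\mu$ is sufficiently regular, the valuations of the $p^{-k_i}u_i$ on $\mathcal V$ are far apart. The zero locus of $J$ in $\mathbb D\times\mathcal V$ is therefore \'etale over the reduced semistable space, and is reduced.

At each point of this locus the monodromy operator vanishes, and weak admissibility forces the ordering $(p^{-k_i}u_i)$ to be non-critical. So all its points lie in $U_{\mathrm{tri}}$, and it is a subspace of $\Xtri$. Since $\mathbb D\times\mathcal V$ is quasi-Stein, the restriction of $\Phi$ to it is an analytic linear combination of generators of $J$. By continuity, $\cE(\Phi)$ kills $\cN_\mu$.
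\end{proof}

\subsection{Local-global compatibility for the general linear group}\label{gl}
Let $x'$ be the point $x$ or one of its companions. Let $\cM^q$ be the completion at $x'$ of $\HH^q(X,\D_\kappa)^{\le h}$, a finite module over the completion $\widehat R$ of $R$. Suppose that $\cM^q\neq0$.

Fix $\alpha\in\Z_p\setminus\Q$, and put $\chi=\psi\langle\omega\rangle^\alpha$ and $\chi'=\chi\langle\omega\rangle$. Cup product with $\chi\circ\det$ identifies $\cM^q$ with the completion at the twisted point, and similarly for $\chi'$. Apply Theorem \ref{boundary} to each twist, with $e=d-q$. This exhibits $\cM^q$ in two ways as a quotient of a completed module $\cN$, and so gives two actions of $R_\infty$.

Let $A^q\subset\End(\cM^q)$ be the local $\widehat R$-algebra generated by these two actions, by $\delta(T)$, and by the limits of the $t_{u,i}$. The two actions give pseudocharacters $\mathsf T,\mathsf T'\colon\Gamma_\infty\to A^q$. We regard continuous representations of $\Gamma_{F,S}$ as representations of $\Gamma_\infty$ by taking limits in $N$.

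\begin{theorem}\label{lgc}
Let $\theta\colon A^q\to E[\epsilon]$ be an $E$-algebra homomorphism, and write $\theta|_\Delta=1+\epsilon\beta_\theta$. There is a deformation $\rho_\theta\colon\Gamma_\infty\to\GL_n(E[\epsilon])$ of $\rho$ with the following properties.
\begin{itemize}
\item[(a)] The pseudocharacter $\theta\circ\mathsf T$ is the trace of
\[
r_\theta=\rho_\theta\chi\omega^{-1}\oplus1\oplus(\rho_\theta\chi\omega^{-1})^\vee .
\]
The analogous deformation for $\mathsf T'$ and $\chi'$ is the twist of $\rho_\theta$ by a character with values in $1+\epsilon E$ which factors through $\langle\omega\rangle$.
\item[(b)] After rescaling $\epsilon$, the cocycle of $\rho_\theta$ is a limit of continuous cocycles $c_N\colon\Gamma_{F,S\cup Q_N}\to\ad\rho^\circ/\varpi^{j_N}$, with $j_N\to\infty$.
\item[(c)] In the eigenbases of Frobenius, the diagonal parts of the $c_N$ on the inertia groups at $Q_N$ converge to $\beta_\theta$, up to a sign independent of the place.
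\item[(d)] For $v\mid p$, the pair $(r_{\theta,v},\theta\circ\dt_v)$ is an $E[\epsilon]$-point of $\Xtri$. Here $\dt_v$ is the shuffle \eqref{shuffle} for the twist by $\chi$. The same holds for $\chi'$.
\end{itemize}
\end{theorem}
\begin{proof}
(a) Let $g=(g_N)\in\Gamma_\infty$. By Chebotarev, $\mathsf T(g)$ is a limit of Hecke operators at places $w_N$ whose Frobenius elements approximate $g_N$ in $R_N$, and also for $\rho$, $\psi$ and $\omega$. By the formula for the Satake map,
\[
\mathsf T(g)=a\chi(g)+1+b\chi(g)^{-1},\qquad \mathsf T'(g)=a\chi'(g)+1+b\chi'(g)^{-1}
\]
for the same operators $a,b$ on $\cM^q$. Their eigenvalues are $\tr(\rho\omega^{-1})(g^{\pm1})$. Thus $\mathsf T=\mathsf T'$ on $\Gamma'=\ker\langle\omega\rangle$.

The three summands are absolutely irreducible on $\Gamma'$, because an enormous group has no non-trivial quotient of $p$-power order. They are distinct on $\Gamma'$, because a sequence of Frobenius elements at Taylor--Wiles places of increasing level lies in $\Gamma'$. Now apply Lemma \ref{reducible}. Self-duality identifies the third summand with the dual of the first, and shows that the middle one is trivial.

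(b) The map $R_\infty\to E[\epsilon]$ factors through $R_\infty[1/p]$ modulo the square of a maximal ideal. So it is continuous, and its image lies in $\O[\epsilon]$ after rescaling $\epsilon$. Modulo $\varpi^j$ it therefore comes from a map $R_N\to\O[\epsilon]/\varpi^j$, for almost all $N$.

The matrix units are combinations of a fixed finite set of group elements. Hence the entries of $\rho_\theta\chi\omega^{-1}$ are the limits of the entries of the first diagonal block over $R_N$. That block is multiplicative modulo $\varpi^j$ for almost all $N$. Otherwise a sequence of counterexamples would violate multiplicativity on $\Gamma_\infty$. After a change of basis it lifts $\rho^\circ\chi\omega^{-1}$ modulo $\varpi^j$ for almost all $N$, for the same reason. This gives the $c_N$.

(c) The identities of Proposition \ref{classical}(a) hold in $A^q$. They express $\tr r_\theta$, on sequences of elements of the Weil groups, as a sum of $2n+1$ characters which are residually distinct on Frobenius. Apply them to an inertia element times an eigenprojector of Frobenius. This identifies the $i$th diagonal entry of $\rho_\theta$ on inertia with the $i$th diamond operator.

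(d) By (a), $\theta$ kills every cycle which involves an off-diagonal entry. So $\theta(\cE(\Phi))=\Phi(r_{\theta,v},\theta\circ\dt_v)$ for all $\Phi$. The space $\mathbb D\times\mathcal T^{2n+1}$ is quasi-Stein, so $\Xtri$ is cut out by global functions. Now apply Theorem \ref{symplectic}.
\end{proof}

\begin{corollary}\label{control}
No companion of $x$ occurs in overconvergent cohomology. Consequently
\[
\HH^*(X,\D_\lambda)_x\cong\HH^*(X,\sigma)_x\cong H^*(X_U,\sigma)_\Pi .
\]
\end{corollary}
\begin{proof}
Suppose that the companion with weights $k_{v,w_v(i)}$ occurs. Then some $\cM^q$ is non-zero. Apply Theorem \ref{lgc}(d) to the closed point, and then Proposition \ref{tri}(b). As $\alpha$ is irrational, the resulting triangulation is a shuffle of triangulations of the three summands.

The orderings of the Frobenius eigenvalues force these triangulations to be twists of \eqref{noncrit} and of its dual. The integers $a_i$ of Proposition \ref{tri}(b) are therefore a shuffle of
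\[
(k_{v,w_v(i)}-k_{v,i})_{i=1,\dots,n},\qquad(0),\qquad(k_{v,i}-k_{v,w_v(i)})_{i=n,\dots,1}.
\]
Since the $k_{v,i}$ decrease, all initial partial sums of these three sequences are $\le0$. Those of the shuffle are $\ge0$. So they all vanish, and $w_v=1$ for all $v$, a contradiction.

The first isomorphism now follows from classicality. For the second, note that $\Pi_p^I$ is an irreducible module for the Iwahori--Hecke algebra. Both its $x$-part and its spherical part are lines, so a Hecke operator at $p$ identifies them.
\end{proof}

\subsection{The main theorem}
From now on $x'=x$. Let $\mathfrak w\subset\widehat R$ be the ideal which fixes the weight. Then $\widehat R/\mathfrak w$ is the completion $\Shat$ of $S_\infty[1/p]$ at the augmentation ideal $\mathfrak a$, a regular local ring of dimension $s$. Put $\bar A^q=A^q/\mathfrak wA^q$.

\begin{proposition}\label{tangent}
For every tangent vector $\theta$ of $\bar A^q$ we have $\beta_\theta\circ\loc=0$. The tangent space of $\bar A^q$ has dimension at most $s-l_0$.
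\end{proposition}
\begin{proof}
The centre of the $E[\epsilon]$-point in Theorem \ref{lgc}(d) lies in $U_{\mathrm{tri}}$. Indeed, no ratio $\varphi_{v,i}/\varphi_{v,j}$ with $i\neq j$ is $1$ or $p$, and $\alpha$ is irrational. By Proposition \ref{tri}(a), $\rho_{\theta,v}$ is trianguline with parameter $(\theta\circ\delta_{v,i})_i$.

This parameter is an unramified deformation of \eqref{noncrit}. As the weights are constant and strictly decreasing, $\rho_{\theta,v}$ is de Rham \cite[\S\S2.3, 2.5]{BC}. By \eqref{local}, its class lies in $H^1_f(F_v,\ad\rho)$.

Let $c\in V^\circ$. Global reciprocity gives
\[
\sum_{v\in S}\langle c_N,c\rangle_v+\sum_{u\in Q_N}\langle c_N,c\rangle_u=0 .
\]
The terms at $S$ tend to zero, by \eqref{local} and the orthogonality of the spaces $H^1_f$. By Theorem \ref{lgc}(c) and local class field theory, the second sum tends to $\pm\beta_\theta(\loc c)$. This proves the first claim.

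Now suppose that $\beta_\theta=0$. The off-diagonal local cohomology at $Q_N$ vanishes. So, modulo any fixed power of $\varpi$, the cocycle $c_N$ is unramified at $Q_N$ for almost all $N$. Hence $\rho_\theta$ comes from a class in $H^1(\Gamma_{F,S},\ad\rho)$, and this class lies in $H^1_f(F,\ad\rho)$.

We claim that $\theta$ is the zero vector if this class vanishes. In that case $\theta\circ\mathsf T$ is constant. So are the $t_{u,i}$, whose values on Frobenius are simple roots of characteristic polynomials. So is $\theta\circ\delta$, by uniqueness of triangulations \cite[\S2.3]{BC}. Finally, the deformation attached to $\mathsf T'$ has the same parameter at $v$ as $\rho_\theta$, and so has the same determinant there. Inertia at $v$ surjects onto the image of $\langle\omega\rangle$, so the twisting character in Theorem \ref{lgc}(a) is trivial. Thus $\theta\circ\mathsf T'$ is constant, which proves the claim.

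Since $\loc$ is injective, the tangent space has dimension at most
\[
(s-\dim V_\Pi)+\dim H^1_f(F,\ad\rho).
\]
By Lemma \ref{GW}, this is at most $s-l_0$.
\end{proof}

\begin{theorem}\label{main}
Let $F$ be totally real, let $p>2n+1$ be totally split in $F$, and let $\Pi$ satisfy \textup{(i)--(iii)}. Then $\dim V_\Pi=l_0$, and there is a unique graded action of $\bigwedge^*V_\Pi^\vee$ on $H^*(X_U,\sigma)_\Pi$ with the following property.
\begin{quote}
Let $u_N$ be Taylor--Wiles places of level $N$, and let $\beta_N\colon\Delta_{u_N}\to\O/p^N$ be homomorphisms such that $\beta_N\circ\loc_{u_N}$ converges to $\ell\in V_\Pi^\vee$. Then every limit point of the operators $T_{u_N,\beta_N}$ acts as $\ell$.
\end{quote}
The action is independent of $\psi$, and the map
\[
\bigwedge\nolimits^*V_\Pi^\vee\otimes H^{q_0}(X_U,\sigma)_\Pi\to H^*(X_U,\sigma)_\Pi
\]
is an isomorphism. In particular, $H^{q_0}(X_U,\sigma)_\Pi$ generates the $\Pi$-part over the derived Hecke algebra.
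\end{theorem}
\begin{proof}
Take the summand at $x$ of the completed slope complex, and reduce it modulo $\mathfrak w$. This gives a perfect complex $K$ over $\Shat$. By Corollary \ref{control} and d\'evissage, $K/\mathfrak a^j$ computes $\HH^*(X,\sigma\otimes S_\infty/\mathfrak a^j)_x$. By $(\star)$, we may take $K$ in degrees $[q_0,q_0+l_0]$.

The support of $K$ is the union of the images of the $\operatorname{Spec}\bar A^q$. By Proposition \ref{tangent}, it has codimension at least $l_0$. By \cite[Lem.~6.2]{CG}, a non-zero complex of this length with support of this codimension resolves its top cohomology, which has depth $s-l_0$. Call this module $\overline\cM$.

The ring $\bar A=\bar A^{q_0+l_0}$ is finite over $\Shat$, acts on $\overline\cM$, and has embedding dimension at most $s-l_0$. So $\bar A$ is regular of dimension $s-l_0$, and $\overline\cM$ is free over it by Auslander--Buchsbaum. On $\overline\cM/\mathfrak a\cong H^{q_0+l_0}(X_U,\sigma)_\Pi$, all generators of $\bar A$ act by scalars. Hence $\bar A/\mathfrak a\bar A=E$, and
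\[
\bar A=\Shat/(f_1,\dots,f_{l_0}),\qquad \overline\cM\cong\bar A^m,
\]
where the $f_i$ are linearly independent in $\mathfrak a/\mathfrak a^2=\Delta\otimes E$.

The span of the $f_i$ is the annihilator of the tangent space of $\bar A$. It contains $\loc(V_\Pi)$ by Proposition \ref{tangent}. By Lemma \ref{GW}, the two spaces are equal and $\dim V_\Pi=l_0$.

The complex $K$ is now a sum of $m$ Koszul complexes on the $f_i$. Therefore
\[
H^{q_0+i}(X_U,\sigma)_\Pi\cong\Big(\bigwedge\nolimits^{l_0-i}V_\Pi\Big)^m .
\]
Each $\beta\in\Hom(\Delta,\O)$ gives a map $\Shat\to E[\epsilon]$, and so a connecting homomorphism $\partial_\beta$ of degree one. On the Koszul complex, $\partial_\beta$ is contraction with $\beta\circ\loc$, up to sign. So the $\partial_\beta$ define a free action of $\bigwedge^*V_\Pi^\vee$. At level $N$ the connecting homomorphism is cup product with $\beta$, so
\[
\partial_\beta=\lim_N\sum_{u\in Q_N}T_{u,\beta|_{\Delta_u}} .
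\]
Here we use that derived Hecke operators commute with the Hecke operators at $p$ in Corollary \ref{control}.

It remains to remove the choices. Pass to a subsequence along which the maps $\loc_u$ and the operators $T_{u,\beta}$ converge in the ordinary sense to their ultralimits. The ultrafilter then plays no role. Any two such systems $(Q_N)$ and $(Q'_N)$ can be made disjoint by passing to further subsequences. Their union is again a system as in Lemma \ref{primes}, and its action agrees with each of theirs. So the action is independent of the system, and by Lemma \ref{primes} it is independent of $\psi$.

Given $(u_N,\beta_N)$ as in the statement, adjoin to a system a subsequence realising the chosen limit point. This proves the reciprocity law. Uniqueness holds because the functionals $\ell$ obtained in this way span $V_\Pi^\vee$.
\end{proof}

\begin{corollary}\label{homology}
Under the same assumptions, the homology $H_*(X_U,\sigma^\vee)_\Pi$ is canonically a free graded module of rank $m$ over $\bigwedge^*V_\Pi$.
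\end{corollary}
\begin{proof}
Let $V_\Pi$ act on $\bigwedge^*V_\Pi^\vee\otimes H^{q_0}(X_U,\sigma)_\Pi$ by contraction, and take the dual.
\end{proof}

\end{document}
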